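\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\field}{\mathfrak F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\aug}{\mathfrak a}
\newcommand{\LL}{\mathrm L}
\renewcommand{\H}{\mathrm H}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
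\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title[Finiteness of derived Jacquet modules]{Finiteness of Derived Jacquet Modules in Natural Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We attach a singular support to every admissible mod $p$ representation of a
$p$-adic Lie group. For a reductive group we prove that the cohomology of the
derived Jacquet functor $\LL(U,-)$ has singular support inside that of the
original representation. This is a Casselman--Osborne theorem in characteristic
$p$. It implies that a representation with nilpotent singular support has
finite-dimensional derived Jacquet modules along a Borel subgroup. For split
groups of semisimple rank two and finite coefficient fields, it has derived
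Jacquet modules of finite length along every proper parabolic subgroup. The
results apply to all subquotients of reductions of Banach representations, and
of families of such, with an infinitesimal character.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The setting}
Let $G$ be the group of points of a connected reductive group over a finite
extension $\field/\Q_p$, let $P=UM$ be a parabolic subgroup, and let $k$ be a
field of characteristic $p$. Heyer \cite{Heyer} constructed the left adjoint
$\LL(U,-)$ of derived parabolic induction for smooth representations over $k$. He
proved that its cohomology functors $\LL^i(U,-)$ send admissible representations
to admissible representations. On these they are, up to a twist and a
renumbering, Emerton's higher ordinary parts \cite{Emerton}.

Over the complex numbers, the admissibility of Jacquet modules is followed by a
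stronger theorem of Casselman \cite{Casselman}: the Jacquet functor preserves
finite length. In particular, the Jacquet module of an irreducible representation
along a Borel subgroup is finite-dimensional. This article is about the
corresponding statements in characteristic $p$.

They do not follow from admissibility, because a torus has many
infinite-dimensional admissible representations. The classical proof does not
carry over either. It uses that the Jacquet functor preserves finite generation,
whereas $\LL^i(U,V)$ for $i<0$ depends on the relations and higher syzygies of
$V$. Already for $\GL_2(\field)$ with $\field\ne\Q_p$, supersingular
representations are not finitely presented \cite{Schraen,Wu}. The extreme degrees
$i=0$ and $i=-\dim U$ are understood for irreducible $V$ \cite{AHV}. As far as we
know, the degrees in between have been controlled only for representations with
an explicit description, such as induced ones. Since $\LL^i(U,-)$ is not exact,
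information about one representation also does not pass to its subquotients.

For real groups the higher Jacquet modules are controlled by the centre of the
enveloping algebra, through the theorem of Casselman--Osborne \cite{CO}. That
centre does not act on a smooth mod $p$ representation. For $\GL_2$ and its inner
form, a substitute was found by Breuil--Herzig--Hu--Morra--Schraen \cite{BHHMS}
and Sorgdrager \cite{Sorgdrager}: a ``Casimir ideal'' in the graded ring of a
carefully filtered Iwasawa algebra. Zhao \cite{Zhao} and Dotto--Le--Le
Hung--Morra \cite{DLLM} recently used it to prove finite length for $\GL_2$. We
introduce an invariant which exists for every $p$-adic Lie group and depends on
no choice of filtration, and we determine how $\LL(U,-)$ affects it.

\subsection{Main results}
Let $\g$ be the Lie algebra of $G$ over $\Q_p$. Choose a small lattice
$\g_0\subseteq\g$ and put $K_n=\exp(p^n\g_0)$. An element $f=\sum a_Xe^X$ of the
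group algebra $\F_p[\g]$ of the additive group $\g$ defines operators
$f_n=\sum a_X\exp(p^nX)$ for $n\gg0$. For an admissible representation $V$ we put
\[
J(V)=\{f\in\F_p[\g] : f_nV^{K_n}=0\text{ for all }n\gg0\}.
\]
The \emph{singular support} $\Sing(V)$ consists of the continuous characters
$\xi\colon\g\to1+C^{\circ\circ}$, with $C$ a non-archimedean field of
characteristic $p$, such that $\sup_{f\in J(V)}|\xi(f)|<1$. It is independent of
$\g_0$, stable under $G$, and can only shrink when we pass to a subquotient.

Write $\g=\uu\oplus\m\oplus\ol\uu$, and extend characters of $\m$ trivially to
$\uu\oplus\ol\uu$. Our main theorem has no hypothesis on $G$, $p$ or $V$ other
than admissibility.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{thm:A}
For every admissible representation $V$ of $G$ and every $i\in\Z$,
\[
\Sing\bigl(\LL^i(U,V)\bigr)\subseteq\Sing(V).
\]
\end{thmintro}

The proof uses that the cohomology of $\exp(p^n\m_0)$ with values in $\LL(U,V)$
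is a quotient of the cohomology of $V$ for subgroups which are much larger than
$K_n$ in the directions $\uu$ and $\ol\uu$. On the latter cohomology $f_n$ acts
through the projection of $f$ to $\F_p[\m]$. It then has to be shown that
operators which kill the invariants $V^{K_n}$ also kill higher cohomology,
uniformly in $n$.

A character $\xi$ has a logarithm in $\g^*\otimes\BB$, where $\BB$ is the period
ring of Fargues--Fontaine. We call $\xi$ \emph{nilpotent} if its logarithm is
nilpotent, and $V$ \emph{nilpotent} if all points of $\Sing(V)$ are. This
condition takes the place of an infinitesimal character. It is stable under
subquotients and extensions.

\begin{thmintro}[Theorem~\ref{thm:nilpotent}]\label{thm:B}
Let $V$ be nilpotent. Then every $\LL^i(U,V)$ is nilpotent, and an open subgroup
of the centre of $M$ acts trivially on it. If $P$ is a Borel subgroup, then every
$\LL^i(U,V)$ is finite-dimensional.
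\end{thmintro}

The representations of arithmetic interest are covered by the following result.
It extends Sorgdrager's method from $\GL_2$ to all groups and all primes.

\begin{thmintro}[Theorem~\ref{thm:infchar}]\label{thm:C}
The reduction of an admissible unitary Banach representation with an
infinitesimal character is nilpotent. More generally, so is the special fibre of
a torsion-free family with an infinitesimal character.
\end{thmintro}

Infinitesimal characters for completed cohomology and for patched modules, also
in families, are the subject of \cite{DPS}. The special fibres of these families
are the mod $p$ Hecke eigenspaces. Whenever Theorem~\ref{thm:C} applies to such a
family, Theorem~\ref{thm:B} applies to \emph{every subquotient} of the
eigenspace, with no genericity assumption. In rank two we obtain the conclusion
of Casselman's theorem for all parabolic subgroups.

\begin{thmintro}[Theorem~\ref{thm:ranktwo}]\label{thm:D}
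Let $k$ be finite and let $G$ be split of semisimple rank at most two, for
example $\GL_3(\field)$, $\mathrm{GSp}_4(\field)$ or $\mathrm G_2(\field)$. If
$V$ is nilpotent, then $\LL^i(U,V)$ has finite length for every proper parabolic
subgroup and every $i$.
\end{thmintro}

We do not prove finite length for Levi subgroups of semisimple rank two or more.
For quasi-split $G$, Theorem~\ref{thm:B} reduces this to the expectation that
nilpotent representations of quasi-split groups have finite length, which we
leave open. Nor do we claim that all irreducible representations are nilpotent.

Several ideas are borrowed. The use of the abelian quotients $K_m/K_{2m}$ goes
back to Howe's work on $p$-adic groups \cite{Howe}. Passing to $p^n$-th powers in
an Iwasawa algebra is central in \cite{AW} and \cite{Sorgdrager}.
Corollary~\ref{cor:admissible} is an analogue of Kobayashi's criterion
\cite{Kobayashi}. The rank one input to Theorem~\ref{thm:D} follows
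\cite{Zhao,DLLM}.

\subsection{Structure of the paper}
In \S\ref{sec:foundations} we collect facts about uniform groups and the ring
$\BB$. The singular support is constructed in \S\ref{sec:SS}.
Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S\ref{sec:Jacquet},
Theorem~\ref{thm:C} in \S\ref{sec:infchar}, and Theorem~\ref{thm:D} in
\S\ref{sec:ranktwo}.

\subsection{Notation and conventions}
Representations are smooth and have coefficients in $k$, unless they are called
Banach representations. Lie algebras and dimensions are taken over $\Q_p$. The
linear dual $V^\vee$ of a representation is a \emph{right} module, with
$(\delta a)(x)=\delta(ax)$. For a compact group $L$, we write $I(L)$ for the
augmentation ideal of $k[[L]]$. The letter $C$ denotes an algebraically closed
field of characteristic $p$, complete for a non-trivial real valuation $v$. Its
valuation ring is $C^\circ$, with maximal ideal $C^{\circ\circ}$. The field $C$ is
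allowed to vary.

\section{Foundations}\label{sec:foundations}
\subsection{Uniform groups}\label{subsec:uniform}
Let $G$ be a $p$-adic Lie group of dimension $d\ge1$. Fix a lattice
$\g_0\subseteq\g$ such that $K=\exp(\g_0)$ is a uniform open subgroup. Every
lattice has this property after scaling by a large power of $p$. Fix a basis
$X_1,\dots,X_d$ of $\g_0$ and put
\[
K_n=\exp(p^n\g_0),\qquad g_i=\exp(X_i),\qquad b_i=g_i-1.
\]
Let $\Lambda=k[[K]]$, let $\aug$ be its maximal ideal, and let $I_n$ be the
kernel of $\Lambda\to k[K/K_n]$. We use the following standard facts; see
\cite{DDMS}, \cite{LvO} and \cite{Kohlhaase}.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} One has $[K_m,K_{m'}]\subseteq K_{m+m'}$. For $m\le m'\le2m$, the
exponential induces a group isomorphism $p^m\g_0/p^{m'}\g_0\cong K_m/K_{m'}$.
\item\label{U2} The ring $\Lambda$ is noetherian. Its elements are the series
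$\sum c_\alpha b^\alpha$ in the ordered monomials, and its $\aug$-adic graded
ring is the polynomial ring on the symbols of the $b_i$. In particular
$\aug^{dp^n}\subseteq I_n\subseteq\aug^{p^n}$.
\item\label{U3} (Artin--Rees.) For a map $u\colon D\to D'$ of finitely generated
$\Lambda$-modules there is an $r$ such that
$u(D)\cap D'\aug^{t+r}\subseteq u(D\aug^t)$ for all $t\ge0$.
\item\label{U4} A representation $V$ is admissible if and only if $V^\vee$ is
finitely generated over $\Lambda$. In that case let $F_\bullet\to V^\vee$ be a
resolution by finite free modules, and let $L\subseteq K$ be open. Then
$\H^i(L,V)$ is finite-dimensional, vanishes for $i>d$, and is dual to
$\H_i(F_\bullet/F_\bullet I(L))$, compatibly with the action of the normalizer of
$L$ in $K$.
\end{enumerate}

\subsection{Characters of the Lie algebra}\label{subsec:characters}
Put $R=\F_p[\g]$, with basis $\{e^X\}_{X\in\g}$. The Frobenius
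$\varphi(f)=f^p$ sends $e^X$ to $e^{pX}$, so $R$ is perfect. By a
\emph{character} of $\g$ we mean a continuous homomorphism
$\xi\colon\g\to1+C^{\circ\circ}$ for some $C$. It extends to a ring homomorphism
$\xi\colon R\to C^\circ$. For a subspace $\h\subseteq\g$, let $\h^\perp$ be the
class of characters which are trivial on $\h$, and let $I(\h)\subseteq R$ be the
ideal generated by the $e^X-1$ with $X\in\h$.

Let $\BB=\BB_C$ be the ring denoted $B$ in \cite{FF}, for the base field $\Q_p$.
We need the following properties from \cite[Ch.~1 and~4]{FF}. The ring $\BB$
contains $W(C^\circ)[1/p]$. For every $s>0$ the formula
\[
v_s\Bigl(\sum p^j[c_j]\Bigr)=\inf_j\bigl(js+v(c_j)\bigr)
\]
extends to a multiplicative valuation on $\BB$, and $v_s(b)=\infty$ only for
$b=0$. Rescaling $v$ does not change $\BB$. The logarithm series defines an
injective $\Q_p$-linear map $1+C^{\circ\circ}\to\BB$, $c\mapsto\log[c]$. If
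$\field/\Q_p$ is finite with maximal unramified subfield $\field_0$, then
$\field\otimes_{\field_0}\BB$ is a domain for each embedding of $\field_0$ into
$W(C^\circ)[1/p]$. In particular $\xi$ determines, and is determined by,
\[
\ell_\xi=\log[\xi(-)]\in\g^*\otimes_{\Q_p}\BB.
\]

\begin{defn}
Let $G$ be reductive. A character $\xi$ is \emph{nilpotent} if $Q(\ell_\xi)=0$
for every homogeneous invariant $Q\in\Sym(\g)^\g$ of positive degree.
\end{defn}

Identify $\g^*$ with $\g$ by a non-degenerate invariant form. The condition then
says that $\ell_\xi$ is a nilpotent element of $\g\otimes\operatorname{Frac}(\BB)$,
that is, its semisimple part is zero. A nilpotent character is trivial on the
centre of $\g$, because central elements are invariants of degree one.

\section{The singular support}\label{sec:SS}
In this section $G$ is any $p$-adic Lie group, and $V$ is an admissible
representation.

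\subsection{Definition and first properties}
Let $R_a=\F_p[p^{-a}\g_0]$, so that $R=\bigcup_aR_a$. For
$f=\sum a_Xe^X\in R_a$ and $n\ge a$ put
\[
f_n=\sum a_X\exp(p^nX)\in\F_p[K_{n-a}].
\]
Note that $(f^p)_n=f_{n+1}$. By \ref{U1}, for fixed $a,b$ and all large $n$,
\begin{equation}\label{eq:ringhom}
R_a\longrightarrow\F_p[K_{n-a}/K_{n+b}],\quad f\longmapsto f_n,\quad
\text{is a ring homomorphism.}
\end{equation}
Hence $J(V)=\{f: f_nV^{K_n}=0\text{ for }n\gg0\}$ is an ideal of $R$. For
$b\in\Z$ we have
\begin{equation}\label{eq:frobJ}
\varphi^b(J(V))=\{f\in R: f_nV^{K_{n+b}}=0\text{ for }n\gg0\}.
\end{equation}

\begin{defn}
The \emph{singular support} $\Sing(V)$ is the class of characters $\xi$ of $\g$
with $\inf_{f\in J(V)}v(\xi(f))>0$. If $G$ is reductive, we call $V$
\emph{nilpotent} if it is admissible and every $\xi\in\Sing(V)$ is nilpotent.
\end{defn}

It is convenient to refine $J(V)$ to a function. With $D=V^\vee$, put
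\[
w(f)=w_V(f)=\liminf_{n\to\infty}\;p^{-n}\sup\{t: Df_n\subseteq D\aug^t\}\in[0,\infty].
\]

\begin{lem}\label{lem:w}
Let $f,g\in R$.
\begin{enumerate}[label=(\alph*)]
\item\label{w-a} One has $w(f+g)\ge\min(w(f),w(g))$, $w(fg)\ge w(f)+w(g)$ and
$w(f^p)=pw(f)$. Moreover $w(e^X-1)\ge p^j$ for $X\in p^j\g_0$ and $j\in\Z$.
\item\label{w-b} One has $\{w>d\}\subseteq J(V)\subseteq\{w\ge1\}$.
\item\label{w-c} A character $\xi$ lies in $\Sing(V)$ if and only if there is a
$\gamma>0$ with $v(\xi(f))\ge\gamma w(f)$ for all $f\in R$.
\end{enumerate}
\end{lem}
\begin{proof}
In \ref{w-a} only the product formula needs an argument. Let $f,g\in R_a$, and
suppose $Df_n\subseteq D\aug^t$ and $Dg_n\subseteq D\aug^{t'}$. Put
$m=\lfloor n/2\rfloor$. By \ref{U2} and Nakayama's lemma, $\aug^t$ is generated as
a left ideal by the elements $b^{\alpha'}b^{p^m\alpha''}$ of degree $t$ with all
$\alpha'_i<p^m$. The factor $y=b^{p^m\alpha''}$ lies in $k[K_m]$ and has degree
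at least $t-dp^m$. By \ref{U1} it commutes with $g_n$ modulo $I_{n+m-a}$. Since
$(fg)_n\equiv f_ng_n$ modulo $I_{2n-2a}$, we obtain for large $n$
\[
D(fg)_n\subseteq D\aug^{t+t'-dp^m}+D\aug^{p^{n+m-a}}.
\]
Divide the exponents by $p^n$ and let $n\to\infty$.

The condition $f_nV^{K_n}=0$ is equivalent to $Df_n\subseteq DI_n$, so \ref{w-b}
follows from \ref{U2}.

In \ref{w-c}, sufficiency follows from \ref{w-b}. Conversely, suppose
$v(\xi(-))\ge\gamma_0>0$ on $J(V)$. If $0<w(f)<\infty$, choose $b\in\Z$ with
$d<p^bw(f)\le pd$. Then $f^{p^b}\in J(V)$, and so
$v(\xi(f))\ge\gamma_0w(f)/pd$. If $w(f)=\infty$, all $p$-power roots of $f$ lie
in $J(V)$, and $\xi(f)=0$.
\end{proof}

\begin{prop}\label{prop:basic}
The class $\Sing(V)$ is independent of $\g_0$ and stable under $G$. If
$0\to V'\to V\to V''\to0$ is exact, then $\Sing(V)=\Sing(V')\cup\Sing(V'')$.
\end{prop}
\begin{proof}
Let $J'(V)$ be defined using a second lattice $\g_0'\supseteq p^b\g_0$. Then
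$\varphi^b(J(V))\subseteq J'(V)$ by \eqref{eq:frobJ}. By symmetry the two
lattices give the same singular support. The lattice $\Ad(g)\g_0$ gives the ideal
$\Ad(g)J(V)$, which proves stability under $G$.

Clearly $w_{V'}\ge w_V$. Applying \ref{U3} to $(V'')^\vee\subseteq V^\vee$ gives
$w_{V''}\ge w_V$. So $\Sing(V')\cup\Sing(V'')\subseteq\Sing(V)$ by
Lemma~\ref{lem:w}\ref{w-c}. By \eqref{eq:ringhom} and left exactness of
invariants, $J(V')J(V'')\subseteq J(V)$. This gives the other inclusion.
\end{proof}

\subsection{A Nullstellensatz}
\begin{prop}\label{prop:null}
Let $\h\subseteq\g$ be a subspace, and suppose $\xi(f)=0$ for all
$\xi\in\Sing(V)\cap\h^\perp$. Then $\sup\{w(f+f'): f'\in I(\h)\}=\infty$.
\end{prop}
\begin{proof}
Denote the supremum by $w'(f)$. By Lemma~\ref{lem:w}\ref{w-a}, $\exp(-w')$ is a
submultiplicative seminorm on $R/I(\h)$. Since $\varphi$ is bijective on $I(\h)$,
we have $w'(f^p)=pw'(f)$. So the seminorm equals its spectral seminorm.

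Suppose $w'(f)<\infty$. In a non-zero commutative Banach ring, the spectral
radius of an element is its maximum on the Berkovich spectrum
\cite[Thm.~1.3.1]{Berkovich}. Hence there is a homomorphism
$x\colon R/I(\h)\to C$ with $v\circ x\ge w'$ and $x(f)\ne0$. By
Lemma~\ref{lem:w}\ref{w-a}, $\xi(X)=x(e^X)$ is a continuous character with values
in $1+C^{\circ\circ}$. It lies in $\Sing(V)\cap\h^\perp$, a contradiction.
\end{proof}

\begin{cor}\label{cor:admissible}
Let $H\subseteq G$ be a compact subgroup with Lie algebra $\h$. If
$\Sing(V)\cap\h^\perp$ contains no non-trivial character, then $V^H$ is
finite-dimensional.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:null} and Lemma~\ref{lem:w}\ref{w-b}, each $e^{X_i}-1$
lies in $\varphi(J(V))+I(\h)$. By \eqref{eq:ringhom} and \eqref{eq:frobJ}, there
is an $n_0$ such that $g_i^{p^n}-1$ kills $V^H\cap V^{K_{n+1}}$ for all $i$ and
all $n\ge n_0$. Thus $V^H\cap V^{K_{n+1}}\subseteq V^{K_n}$ for $n\ge n_0$. As
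$V$ is smooth, $V^H\subseteq V^{K_{n_0}}$.
\end{proof}

\begin{cor}\label{cor:centre}
Let $\mathfrak z$ be the Lie algebra of the centre $Z$ of $G$. If
$\Sing(V)\subseteq\mathfrak z^\perp$, then an open subgroup of $Z$ acts trivially
on $V$.
\end{cor}
\begin{proof}
Let $X\in\mathfrak z$ be small enough that $\exp(X)\in K\cap Z$, and put
$x=\exp(X)-1$. Then $(e^X-1)_n=x^{p^n}$, and $w(e^X-1)=\infty$ by
Proposition~\ref{prop:null} with $\h=0$.

Let $D'$ be the quotient of $V^\vee$ by its $x$-power torsion. By \ref{U3} there
is an $r$ such that, for $\delta\in D'$, the relation $\delta x\in D'\aug^{t+r}$
implies $\delta\in D'\aug^t$. For large $n$ we have
$D'x^{p^n}\subseteq D'\aug^{rp^n+1}$. Hence $D'=D'\aug$, so $D'=0$. Therefore $x$
is nilpotent on $V^\vee$, and $\exp(p^jX)$ acts trivially for some $j$. Apply
this to a basis of $\mathfrak z$.
\end{proof}

\section{The singular support of derived Jacquet modules}\label{sec:Jacquet}
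\subsection{Annihilating higher cohomology}
We keep the notation of \S\ref{sec:SS}, and fix an integer $c$ with $p^c>d$. If
$K_n\subseteq L\subseteq K_{n-a}$ and $n\ge2a$, then $L$ is normal in $K_{n-a}$ by
\ref{U1}. So $R_a$ acts on $\H^i(L,V)$ through $f\mapsto f_n$.

\begin{prop}\label{prop:higher}
Let $V$ be admissible and $f\in\varphi^c(J(V))\cap R_a$. For all large $n$, the
operator $f_n$ is zero on $\H^i(L,V)$ for every $i$ and every subgroup $L$ with
$K_n\subseteq L\subseteq K_{n-a}$.
\end{prop}
\begin{proof}
Choose a resolution $(F_\bullet,\partial)$ of $F_{-1}=V^\vee$ by finite free
$\Lambda$-modules. Choose $r$ as in \ref{U3} for the maps
$\partial\colon F_i\to F_{i-1}$ with $0\le i\le d$. Put
\[
t_i=p^{n+c}-(i+1)r,\qquad\Lambda'=k[[K_{n-a}]].
\]
Take $n$ so large that $t_d\ge dp^n$, that $2n-2a\ge n+c$, and that $f_n$ kills
$V^{K_{n+c}}$. Right multiplication by $f_n$ commutes with $\partial$. It maps
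$F_{-1}$ into $F_{-1}I_{n+c}\subseteq F_{-1}\aug^{t_{-1}}$.

Put $h_{-2}=0$ and $h_{-1}=0$. For $0\le i\le d$ we construct $\Lambda'$-linear
maps $h_i\colon F_i\to F_{i+1}$ such that
\[
\theta_i(y)=yf_n-\partial h_i(y)-h_{i-1}(\partial y)
\]
lies in $F_i\aug^{t_i}$ for all $y\in F_i$. We have just checked this for $i=-1$.

The module $F_i$ is finite free over $\Lambda'$. Let $e$ be a basis element and
put $y=ef_n-h_{i-1}(\partial e)$. By induction,
\[
\partial y=\theta_{i-1}(\partial e)\in F_{i-1}\aug^{t_{i-1}}.
\]
By the choice of $r$, we have $\partial y=\partial y'$ for some
$y'\in F_i\aug^{t_i}$. Choose $h_i(e)$ with $\partial h_i(e)=y-y'$, and extend
$\Lambda'$-linearly. For $\lambda\in\Lambda'$ we get
\[
\theta_i(e\lambda)=y'\lambda+e(\lambda f_n-f_n\lambda).
\]
The commutator lies in $I_{2n-2a}\subseteq\aug^{p^{n+c}}$ by \ref{U1}. This
completes the construction.

Now $F_i\aug^{t_i}\subseteq F_iI_n\subseteq F_iI(L)$. The $h_i$ are
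$\Lambda'$-linear, so they descend to $F_\bullet/F_\bullet I(L)$. There they form
a homotopy between $f_n$ and zero in degrees at most $d$. We conclude by
\ref{U4}.
\end{proof}

For a bounded complex $Y$ of representations, put
\[
J^*(Y)=\{f\in R: f_n\text{ kills }\H^i(K_n,Y)\text{ for all $i$, when }n\gg0\}.
\]
This is an ideal by \eqref{eq:ringhom}.

\begin{cor}\label{cor:complex}
If $Y$ is bounded with admissible cohomology, then there is an $m\ge0$ such that
$\varphi^m(J^*(Y))\subseteq J(\H^j(Y))$ for all $j$.
\end{cor}
\begin{proof}
We use induction on the number of non-zero cohomology groups. Let $W=\H^j(Y)$ be
the lowest one, let $Y'=\tau^{>j}Y$, and let $f\in J^*(Y)$. Since
$\H^j(K_n,Y)=W^{K_n}$, we have $f\in J(W)$. By Proposition~\ref{prop:higher} with
$L=K_n$, we get $f^{p^c}\in J^*(W)$. The $K$-equivariant exact sequences
\[
\H^i(K_n,Y)\longrightarrow\H^i(K_n,Y')\longrightarrow\H^{i+1-j}(K_n,W)
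\]
show that $f^{p^c+1}\in J^*(Y')$. Hence
$\varphi^{c+1}(J^*(Y))\subseteq J^*(Y')$, and the induction hypothesis applies to
$Y'$.
\end{proof}

\subsection{Jacquet modules at a variable level}
Let now $G$ be reductive, let $P=UM$ be a parabolic subgroup, and let $\ol U$ be
the opposite unipotent radical. Choose $\g_0$ of the form
$\uu_0\oplus\m_0\oplus\ol\uu_0$, and put $M_n=\exp(p^n\m_0)$. Choose $z$ in the
centre of $M$ with $\Ad(z)\uu_0\subseteq p\uu_0$ and
$\Ad(z^{-1})\ol\uu_0\subseteq p\ol\uu_0$. A cocharacter defining $P$, evaluated at
a large power of $p$, will do.

We recall what we need from \cite{Heyer}. Let $U'=\exp(p^j\uu_0)$ with $j\ge0$.
For a representation $W$ of $G$, the Hecke operator on $W^{U'}$ is
\[
h_z(x)=\sum_{u\in U'/zU'z^{-1}}uzx.
\]
By \cite[Thm.~B]{Heyer}, $\LL(U,V)$ is obtained from
$\mathrm R\H^0(U',V)[\dim U]$ by inverting $h_z$ and twisting by a smooth
character. This character is trivial on pro-$p$ subgroups. If $V$ is admissible,
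then $\LL(U,V)$ is bounded with admissible cohomology \cite[Thm.~C and
\S4.2]{Heyer}.

For $a\ge0$ and $n\ge2a$, consider
\[
L_{n,a}=\exp\bigl(p^{n-a}\uu_0\oplus p^n\m_0\oplus p^{n-a}\ol\uu_0\bigr).
\]
The lattice on the right is powerful, so $L_{n,a}$ is a uniform group. It lies
between $K_n$ and $K_{n-a}$. An ordered basis adapted to the direct sum gives the
Iwahori decomposition
\[
L_{n,a}=U'M_n\ol U',\qquad U'=\exp(p^{n-a}\uu_0),\quad\ol U'=\exp(p^{n-a}\ol\uu_0).
\]
The group $M_{n-a}$ normalizes all three factors. The next lemma is the argument
of \cite[\S4.2]{Heyer} and \cite[Lem.~3.4.5]{Emerton}, with attention to this
action.

\begin{lem}\label{lem:hecke}
Let $V$ be admissible. For each $i$ there is an $M_{n-a}$-equivariant surjection
\[
\H^{i+\dim U}(L_{n,a},V)\longrightarrow\H^i\bigl(M_n,\LL(U,V)\bigr).
\]
\end{lem}
\begin{proof}
Write $L=L_{n,a}$, and let $V\to\mathcal I^\bullet$ be an injective resolution.
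Each $\mathcal I^j$ remains injective on compact subgroups. So
$(\mathcal I^j)^{U'}$ is injective over $M_{n-a}$, and
$\varinjlim_{h_z}(\mathcal I^j)^{U'}$ is $M_n$-acyclic. Therefore
\[
\H^i\bigl(M_n,\LL(U,V)\bigr)\cong
\H^{i+\dim U}\Bigl(\varinjlim_{h_z}(\mathcal I^\bullet)^{U'M_n}\Bigr).
\]

For $m\ge0$, the Iwahori decomposition gives
$L\cap z^mLz^{-m}=(z^mU'z^{-m})M_n\ol U'$. The cosets of this subgroup in $L$ are
represented by $U'/z^mU'z^{-m}$. Hence, if $x$ is fixed by $U'M_n$ and by
$z^{-m}\ol U'z^m$, then $h_z^m(x)$ is fixed by $L$. It follows that $h_z$
preserves $(\mathcal I^j)^L$. It also follows that every element of
$(\mathcal I^j)^{U'M_n}$ is sent into $(\mathcal I^j)^L$ by some power of $h_z$.
Thus
\[
\H^i\bigl(M_n,\LL(U,V)\bigr)\cong\varinjlim_{h_z}\H^{i+\dim U}(L,V).
\]
A finite-dimensional vector space surjects onto its colimit along an
endomorphism. All maps commute with $M_{n-a}$, because this group centralizes $z$
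and normalizes $U'$ and $L$.
\end{proof}

\subsection{Proof of the main theorem}
Let $q\colon\F_p[\g]\to\F_p[\m]$ be induced by the projection along
$\uu\oplus\ol\uu$. A character $\xi$ of $\m$ is identified with the character
$\xi\circ q$ of $\g$.

\begin{thm}\label{thm:main}
Let $V$ be an admissible representation of $G$. There is an $m\ge0$ such that
\[
\varphi^m\bigl(q(J(V))\bigr)\subseteq J\bigl(\LL^i(U,V)\bigr)\qquad\text{for all }i.
\]
Consequently $\Sing(\LL^i(U,V))\subseteq\Sing(V)$.
\end{thm}
\begin{proof}
Let $f\in\varphi^c(J(V))$, and choose $a$ with $f\in R_a$. By
Proposition~\ref{prop:higher}, $f_n$ kills $\H^*(L_{n,a},V)$ for large $n$.

The group $K_{n-a}$ acts on this cohomology through $K_{n-a}/L_{n,a}$. Let
$X\in p^{-a}\g_0$ have component $X_\m$ in $\m$. By \ref{U1}, the elements
$\exp(p^nX)$ and $\exp(p^nX_\m)$ have the same image in this quotient. So $f_n$
acts in the same way as $q(f)_n\in\F_p[M_{n-a}]$.

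By Lemma~\ref{lem:hecke}, $q(f)_n$ therefore kills $\H^*(M_n,\LL(U,V))$ for large
$n$. We have shown that
\[
\varphi^c\bigl(q(J(V))\bigr)\subseteq J^*\bigl(\LL(U,V)\bigr).
\]
Corollary~\ref{cor:complex}, applied to the group $M$, gives the first assertion.

Let $\xi\in\Sing(\LL^i(U,V))$, say $v(\xi(-))\ge\gamma>0$ on $J(\LL^i(U,V))$.
Then $v(\xi(q(f)))\ge p^{-m}\gamma$ for all $f\in J(V)$. Hence
$\xi\circ q\in\Sing(V)$.
\end{proof}

\begin{thm}\label{thm:nilpotent}
Let $V$ be a subquotient of a nilpotent representation of $G$, and let $i\in\Z$.
\begin{enumerate}[label=(\alph*)]
\item The $M$-representation $\LL^i(U,V)$ is nilpotent.
\item An open subgroup of the centre of $M$ acts trivially on $\LL^i(U,V)$.
\item If $P$ is a Borel subgroup, then $\LL^i(U,V)$ is finite-dimensional.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prop:basic}, $V$ is nilpotent. Let
$\xi\in\Sing(\LL^i(U,V))$. By Theorem~\ref{thm:main}, $\xi\circ q$ is nilpotent.
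Under an invariant form, the orthogonal complement of $\uu\oplus\ol\uu$ is $\m$.
So $\ell_{\xi\circ q}$ is the image of $\ell_\xi$ under $\m\subseteq\g$. This
inclusion preserves Jordan decompositions, so $\xi$ is nilpotent. This proves
(a).

Nilpotent characters are trivial on the centre of $\m$, so (b) follows from
Corollary~\ref{cor:centre}. In (c) the group $M$ is a torus. An admissible
representation on which an open subgroup acts trivially is finite-dimensional.
\end{proof}

\begin{cor}
Let $V$ be nilpotent and let $P=UM$ be a Borel subgroup. Then
$\Ext^j_G(V,\operatorname{Ind}_P^GW)$ is finite-dimensional for every $j$ and
every admissible $M$-representation $W$, of finite length or not.
\end{cor}
\begin{proof}
By adjunction there is a spectral sequence converging to these groups, with terms
\[
\Ext^i_M\bigl(\LL^{-j}(U,V),W\bigr)=\H^i\bigl(M,\LL^{-j}(U,V)^*\otimes W\bigr).
\]
The equality holds because $\LL^{-j}(U,V)$ is finite-dimensional. For the same
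reason the coefficients on the right are admissible. The group $M/M_0$ is
finitely generated abelian, so \ref{U4} and the Hochschild--Serre spectral
sequence show that the terms are finite-dimensional.
\end{proof}

\section{Representations with an infinitesimal character}\label{sec:infchar}
\subsection{The statement}
Let $G$ be reductive. Let $E/\Q_p$ be finite, with ring of integers $\cO$,
uniformizer $\varpi$ and residue field $k$. Put $A=\cO[[x_1,\dots,x_h]]$ with
$h\ge0$. We identify $A[[K]]$ with $\cO[[K\times\Z_p^h]]$. Let $\mathcal D$ be the
locally analytic distribution algebra of $K\times\Z_p^h$ over $E$. It contains
the enveloping algebra of $\g$, and also the power series in $x$ which converge
on the open unit polydisc.

\begin{defn}
A \emph{family with an infinitesimal character} is a finitely generated,
$\varpi$-torsion-free right $A[[K]]$-module $\mathbf D$ with the following
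property. For each $\Omega$ in the centre of the enveloping algebra there is a
series $\zeta(\Omega)\in E[[x]]$, convergent on the open unit polydisc, such that
$\Omega-\zeta(\Omega)$ kills $\mathbf D\otimes_{A[[K]]}\mathcal D$. The
\emph{special fibre} is the admissible representation $V$ with
$V^\vee=\mathbf D/(\varpi,x)\mathbf D$.
\end{defn}

Suppose $h=0$ and $\mathbf D$ is dual to the unit ball of an admissible unitary
Banach representation $\Pi$. Then $\mathbf D\otimes\mathcal D$ is the dual of the
space of locally analytic vectors of $\Pi$ \cite[Thm.~7.1]{ST}. So the definition
asks that these vectors have an infinitesimal character, and $V$ is the reduction
of the unit ball.

\begin{thm}\label{thm:infchar}
The special fibre of a family with an infinitesimal character is nilpotent.
\end{thm}

As in \cite{Sorgdrager}, we let $\Omega$ act at radii close to $1$ and carry the
resulting relations to characteristic $p$. Witt vectors allow us to use all these
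relations at once, without computing any symbols.

\subsection{An orthogonal basis}
For integers $\sigma\ge2$ and $\tau\ge1$, define on $A[[K]]$
\[
v_{\sigma,\tau}\Bigl(\sum c_{\beta\alpha}x^\beta b^\alpha\Bigr)
=\inf\bigl(\sigma v_\varpi(c_{\beta\alpha})+\tau|\beta|+|\alpha|\bigr).
\]
By \cite[\S4]{ST}, this function satisfies
$v_{\sigma,\tau}(\lambda\lambda')\ge v_{\sigma,\tau}(\lambda)+v_{\sigma,\tau}(\lambda')$
and
\begin{equation}\label{eq:commute}
v_{\sigma,\tau}\bigl(b^\alpha b^{\alpha'}-b^{\alpha+\alpha'}\bigr)>|\alpha|+|\alpha'|.
\end{equation}
The algebra $\mathcal D$ maps to the completion of $A[[K]][1/p]$ for
$v_{\sigma,\tau}$.

Write $\mathbf D=\mathbf F/\mathbf N$, with $\mathbf F$ free on finitely many
generators $e_i$. A \emph{monomial} is an element $\mu=e_ix^\beta b^\alpha$. We put
$|\mu|_x=|\beta|$ and $|\mu|_b=|\alpha|$, and extend $v_{\sigma,\tau}$ to
$\mathbf F$ by the same formula. The following lemma is a form of Hironaka
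division. It replaces the torsion-freeness of graded modules used in \cite{ST}
and \cite{Sorgdrager}.

\begin{lem}\label{lem:basis}
There are a set $\mathcal B$ of monomials and an integer $\kappa\ge2$ such that
$\mathbf F=\mathbf N\oplus\prod_{\mu\in\mathcal B}\cO\mu$, and such that the
projection onto the second summand does not decrease $v_{\sigma,\tau}$ whenever
$\tau\ge\kappa$ and $\sigma\ge\kappa\tau$.
\end{lem}
\begin{proof}
Order the monomials first by $|\mu|_x$, then by $|\mu|_b$, then
lexicographically. This is a well-ordering. As $\mathbf D$ is torsion-free,
$\ol{\mathbf N}=\mathbf N/\varpi$ embeds in $\mathbf F/\varpi$. Let $\mathcal E$
be the set of least monomials of the non-zero elements of $\ol{\mathbf N}$, and
let $\mathcal B$ be its complement.

By \eqref{eq:commute}, $\mathcal E$ is stable under increasing the exponents. By
Dickson's lemma it is generated by finitely many monomials $\mu_j$. Choose
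$y_j\in\mathbf N$ whose reduction has least monomial $\mu_j$, and whose
coefficient at $\mu_j$ is $1$. Let $\kappa\ge2$ exceed all $|\mu_j|_x$ and all
$|\mu_j|_b$. For $\tau\ge\kappa$ and $\sigma\ge\kappa\tau$ we have
\[
v_{\sigma,\tau}(\mu_j)<\tau(|\mu_j|_x+1)\le\sigma.
\]
So every other term of $y_j$ either has larger valuation than $\mu_j$, or belongs
to a later monomial with the same two degrees. By \eqref{eq:commute}, the
analogous statement holds for $y_jx^\beta b^\alpha$.

Let $y\in\mathbf F$ have valuation $t$. Only finitely many terms of $y$ have
valuation $t$. We remove those supported on $\mathcal E$, in increasing order, by
subtracting multiples of the $y_jx^\beta b^\alpha$ which have valuation $t$. We
put the remaining terms of valuation $t$ aside and continue with $t+1$. Since
$\mathbf N$ is closed, this writes $y$ as an element of $\mathbf N$ plus a series
which is supported on $\mathcal B$ and has valuation at least $t$.

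Finally, suppose $0\ne y\in\mathbf N$ is supported on $\mathcal B$. As
$\mathbf D$ is torsion-free, we may divide by a power of $\varpi$ and assume that
$y$ has non-zero reduction. Its least monomial then lies in
$\mathcal E\cap\mathcal B$, which is empty.
\end{proof}

We identify $\mathbf D$ with $\prod_{\mathcal B}\cO\mu$. For $(\sigma,\tau)$ as in
the lemma, we then have
\[
v_{\sigma,\tau}(\delta\lambda)\ge v_{\sigma,\tau}(\delta)+v_{\sigma,\tau}(\lambda)
\qquad(\delta\in\mathbf D,\ \lambda\in A[[K]]).
\]
Hence the completion of $\mathbf D[1/p]$ is a $\mathcal D$-module, on which
$\Omega$ acts as $\zeta(\Omega)$.

For $\lambda\in\Q_p[K]$ and $\mu\in\mathcal B$, write
$\mu\lambda=\sum_{\nu\in\mathcal B}c_{\mu\nu}\nu$. To each non-zero entry attach
the integers
\[
j=v_\varpi(c_{\mu\nu}),\qquad\Delta_x=|\nu|_x-|\mu|_x,\qquad\Delta_b=|\nu|_b-|\mu|_b.
\]
Then $\ord_{\sigma,\tau}(\lambda)=\inf(\sigma j+\tau\Delta_x+\Delta_b)$ is the
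valuation of $\lambda$ as an operator on $\mathbf D[1/p]$. For
$\lambda\in\Z_p[K]$ it is non-negative. Taking $\sigma=\kappa\tau$, first with
$\tau\to\infty$ and then with $\tau=\kappa$, we find for such $\lambda$
\begin{equation}\label{eq:entries}
\kappa j+\Delta_x\ge0,\qquad\kappa(\kappa j+\Delta_x)+\Delta_b\ge0.
\end{equation}

\subsection{Passage to characteristic \texorpdfstring{$p$}{p}}
Write $v^{(n)}$ and $\ord^{(n)}$ for the functions attached to
$(\sigma,\tau)=(2\kappa p^n,p^n)$. Put $s=2\kappa v_\varpi(p)$, so that
$v^{(n)}(p)=sp^n$. For $g\in K$, the binomial expansion gives
\begin{equation}\label{eq:binomial}
v^{(n)}\bigl(g^{p^m}-1\bigr)\ge\min_{0\le i\le m}\bigl(p^{m-i}+isp^n\bigr).
\end{equation}
Define $\Phi_n$ for $\Phi\in\Q_p[\g]$ by the same formula as $f_n$, and put
\[
\widetilde w(\Phi)=\liminf_{n\to\infty}\;p^{-n}\ord^{(n)}(\Phi_n).
\]
Apply \eqref{eq:binomial} with $m=2n-2a$. Together with \ref{U1}, it shows that
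\begin{equation}\label{eq:almost}
p^{-n}v^{(n)}\bigl((\Phi\Psi)_n-\Phi_n\Psi_n\bigr)\longrightarrow\infty.
\end{equation}
Hence $\widetilde w(\Phi\Psi)\ge\widetilde w(\Phi)+\widetilde w(\Psi)$. Moreover
$\widetilde w$ is ultrametric, and $\widetilde w(p\Phi)=s+\widetilde w(\Phi)$.

For $f\in R$ with a lift $\Phi\in\Z_p[\g]$, put
\[
\ol w(f)=\liminf_{n\to\infty}\;p^{-n}\inf\{\Delta_b:\text{entries of $\Phi_n$ with }j=\Delta_x=0\}.
\]
This does not depend on the lift. It is non-negative by \eqref{eq:entries}, and
$\ol w(f^p)=p\ol w(f)$.

\begin{lem}\label{lem:compare}
With this notation,
$\min(\ol w(f),1)\le\widetilde w(\Phi)\le\ol w(f)\le w_V(f)$.
\end{lem}
\begin{proof}
An entry contributes $p^n(2\kappa j+\Delta_x)+\Delta_b$ to $\ord^{(n)}$. For
$j=\Delta_x=0$ this is $\Delta_b$, which gives the middle inequality. By
\eqref{eq:entries}, any other entry contributes at least
\[
(p^n-\kappa)(\kappa j+\Delta_x)+p^n\kappa j\ge p^n-\kappa
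\]
for large $n$. This gives the first inequality.

The module $V^\vee$ is topologically spanned by the $\mu\in\mathcal B$ with
$|\mu|_x=0$. In $V^\vee$, only entries with $j=\Delta_x=0$ contribute to
$\mu f_n$. The corresponding $\nu$ lie in $V^\vee\aug^{|\nu|_b}$, and
$|\nu|_b\ge\Delta_b$. This gives the last inequality.
\end{proof}

As $R$ is perfect, the image of $\Phi\in\Z_p[\g]$ under the homomorphism
$\Z_p[\g]\to W(R)$, $e^X\mapsto[e^X]$, has a unique expansion
$\sum_{i\ge0}p^i[\Phi^{(i)}]$.

\begin{lem}\label{lem:witt}
One has $\ol w(\Phi^{(i)})\ge\widetilde w(\Phi)-is$ for all $\Phi\in\Z_p[\g]$ and
$i\ge0$.
\end{lem}
\begin{proof}
We use induction on $i$. The case $i=0$ is part of Lemma~\ref{lem:compare}. Let
$i\ge1$, and let $t$ be a real number with $0\le t\le\widetilde w(\Phi)$. Choose
$m\ge i$ with $p^m\ge t$, and let $\Psi\in\Z_p[\g]$ lift $(\Phi^{(0)})^{1/p^m}$.

Since $\ol w(\Phi^{(0)})\ge t$, Lemma~\ref{lem:compare} gives
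$\widetilde w(\Psi)\ge t/p^m$. Hence $\widetilde w(\Psi^{p^m})\ge t$. Write
$\Phi-\Psi^{p^m}=p\Phi'$ with $\Phi'\in\Z_p[\g]$. Then
$\widetilde w(\Phi')\ge t-s$. In $W(R)$ we have $\Psi^{p^m}\equiv[\Phi^{(0)}]$
modulo $p^{m+1}$, so $\Phi'^{(i-1)}=\Phi^{(i)}$. By induction,
$\ol w(\Phi^{(i)})\ge t-is$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infchar}]
Let $\xi\in\Sing(V)$. By Lemma~\ref{lem:w}\ref{w-c}, we may rescale the valuation
of $C$ so that $v(\xi(f))\ge w_V(f)$ for all $f$. Let
$[\xi]\colon\Q_p[\g]\to\BB$ be the homomorphism $e^X\mapsto[\xi(X)]$. For integral
$\Phi$ we have $[\xi](\Phi)=\sum p^i[\xi(\Phi^{(i)})]$. So
Lemmas~\ref{lem:compare} and~\ref{lem:witt} give
\begin{equation}\label{eq:gauss}
v_s\bigl([\xi](\Phi)\bigr)\ge\widetilde w(\Phi).
\end{equation}
Multiplying by powers of $p$ extends this to all $\Phi\in\Q_p[\g]$.

Let $Q\in\Sym(\g)^\g$ be homogeneous of degree $r>0$, written as a polynomial in
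$X_1,\dots,X_d$. Its symmetrization $\Omega$ is central in the enveloping
algebra. Put
\[
\log_N(T)=\sum_{j=1}^N(-1)^{j-1}\frac{(T-1)^j}{j},\qquad
\Phi^N=Q\bigl(\log_N(e^{X_1}),\dots,\log_N(e^{X_d})\bigr)\in\Q_p[\g].
\]
As $N\to\infty$, the elements $[\xi](\Phi^N)$ converge to $Q(\ell_\xi)$. By
\eqref{eq:gauss}, it suffices to prove that $\widetilde w(\Phi^N)\to\infty$.

Below, $O(1)$ denotes constants independent of $n$ and $N$. Put
$\rho_N=\inf_{j>N}(j-s\log_pj)$, which tends to $\infty$. Let $X\in\g_0$ and
$g=\exp(X)$. By \eqref{eq:binomial} we have $v^{(n)}(g^{p^n}-1)\ge p^n$. Since
$p^nX=\log(g^{p^n})$ in $\mathcal D$, it follows that
\[
v^{(n)}(p^nX)\ge\rho_0p^n,\quad
v^{(n)}\bigl(\log_N(g^{p^n})\bigr)\ge\rho_0p^n,\quad
v^{(n)}\bigl(p^nX-\log_N(g^{p^n})\bigr)\ge\rho_Np^n.
\]
Let $\Omega'$ be the element of the enveloping algebra obtained by writing $Q$ in
ordered monomials. These estimates and \eqref{eq:almost} give, for fixed $N$ and
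large $n$,
\[
v^{(n)}\bigl((\Phi^N)_n-p^{nr}\Omega'\bigr)\ge\bigl(\rho_N-O(1)\bigr)p^n.
\]
The element $\Omega-\Omega'$ has degree less than $r$. Therefore
\[
v^{(n)}\bigl(p^{nr}(\Omega-\Omega')\bigr)\ge\bigl(ns-O(1)\bigr)p^n.
\]
Finally, $p^{nr}\Omega$ acts on the completion of $\mathbf D[1/p]$ as
$p^{nr}\zeta(\Omega)$. The series $\zeta(\Omega)$ converges on the open unit
polydisc, and $v^{(n)}(x_i)/v^{(n)}(p)$ is independent of $n$. So
\[
v^{(n)}\bigl(p^{nr}\zeta(\Omega)\bigr)\ge\bigl(nrs-O(1)\bigr)p^n.
\]
Combining the three estimates and letting $n\to\infty$, we obtain
$\widetilde w(\Phi^N)\ge\rho_N-O(1)$.
\end{proof}

\section{The example of groups of rank two}\label{sec:ranktwo}
In this section $k$ is finite. We regard representations as representations over
$\F_p$, which does not change $J(V)$.

\subsection{Levi subgroups of semisimple rank one}
Let $M$ be split of semisimple rank one over $\field$. There is a homomorphism
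$\SL_2(\field)\to M$ which induces a decomposition
$\m=\mathfrak z\oplus\mathfrak{sl}_2(\field)$, where $\mathfrak z$ is the centre.
For $\GL_2$, $p>2$ and representations satisfying the Casimir condition, the
results of this subsection are due to Zhao \cite{Zhao} and Dotto--Le--Le
Hung--Morra \cite{DLLM}. We carry out their strategy with singular supports.

Let $\varpi_\field$ be a uniformizer of $\field$, and put
\[
\theta=\begin{pmatrix}0&1\\\varpi_\field&0\end{pmatrix},\qquad\mathfrak t=\field\theta.
\]
Let $\mathfrak t_0\subseteq\mathfrak t\cap\m_0$ be a small $\cO_\field$-lattice,
and let $T_0=\exp(\mathfrak t_0)\cong\cO_\field$.

We use a theorem of Ardakov \cite[Cor.~8.1]{Ardakov}. Let $\Gamma$ be a closed
group of automorphisms of $\Z_p^r$ which is trivial modulo $p$, and suppose that
every non-zero $\Gamma$-stable closed subgroup is open. Then the only
$\Gamma$-stable primes of $\F_p[[\Z_p^r]]$ are zero and the maximal ideal. This
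applies to every small open subgroup of $\cO_\field^\times$ acting on
$\cO_\field$.

\begin{lem}\label{lem:torus}
Let $W$ be a nilpotent representation of $M$.
\begin{enumerate}[label=(\alph*)]
\item\label{torus-a} The module $W^\vee$ is finitely generated over
$\F_p[[T_0]]$.
\item\label{torus-b} If $W^\vee$ is torsion over $\F_p[[T_0]]$, then
$\SL_2(\field)$ acts trivially on $W$.
\end{enumerate}
\end{lem}
\begin{proof}
\ref{torus-a} Let $\xi\in\Sing(W)\cap\mathfrak t^\perp$. It is trivial on
$\mathfrak z$. The trace form identifies $\ell_\xi$ with a matrix
\[
\begin{pmatrix}y&y'\\-\varpi_\field y'&-y\end{pmatrix},\qquad
y,y'\in\field\otimes_{\Q_p}\BB.
\]
Nilpotence means $y^2=\varpi_\field y'^2$. The ring $\field\otimes_{\Q_p}\BB$ is a
product of rings $\field\otimes_{\field_0}\BB$. Each factor remains a domain after
adjoining $\sqrt{\varpi_\field}$, by \S\ref{subsec:characters}. In each factor we
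get $y=\pm\sqrt{\varpi_\field}\,y'$, which forces $y=y'=0$. So $\xi$ is trivial.
By Corollary~\ref{cor:admissible}, $W^{T_0}$ is finite-dimensional, and
\ref{torus-a} follows from Nakayama's lemma.

\ref{torus-b} Let $0\ne f\in\F_p[[T_0]]$ annihilate $W$. Choose
$f^{[j]}\in\F_p[\mathfrak t_0]$ congruent to $f$ modulo the ideal generated by
$I(T_0^{p^j})$. Then $(f^{[j]})_n=(f^{[j]})^{p^n}$ is congruent to $f^{p^n}$
modulo the ideal generated by $I(T_0^{p^{n+j}})$. So
$f^{[j]}\in\varphi^j(J(W))$ by \eqref{eq:frobJ}. Letting $j\to\infty$, we find
that $\xi(f)=0$ for every $\xi\in\Sing(W)$.

Let $\mathfrak b\subseteq\mathfrak{sl}_2(\field)$ be the upper triangular
subalgebra. It is a complement to $\mathfrak t$. Suppose that
$\Sing(W)\cap\mathfrak b^\perp$ contains a non-trivial character $\psi$. Then
$\psi$ is non-trivial on $\mathfrak t_0$. Its conjugates under the diagonal torus
lie in $\Sing(W)$, and they restrict to the characters $X\mapsto\psi(u^2X)$ of
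$\mathfrak t$, for $u\in\field^\times$.

Consider the common kernel in $\F_p[[T_0]]$ of these characters, for
$u\in\cO_\field^\times$. It is a radical ideal which contains $f$ and is not
maximal. It is stable under an open subgroup of $\cO_\field^\times$, so each of
its finitely many minimal primes is stable under a smaller open subgroup. This
contradicts Ardakov's theorem.

By Corollary~\ref{cor:admissible}, $W^{B_0}$ is therefore finite-dimensional for
every compact open subgroup $B_0$ of the upper triangular group in
$\SL_2(\field)$. Take $B_0=A_0U_0$, with $A_0$ diagonal and $U_0$ unipotent with
entry in $p^j\cO_\field$. For $t=\diag(p^{-1},p)$ we have
$tB_0t^{-1}\supseteq B_0$. So $tW^{B_0}\subseteq W^{B_0}$, with equality for
dimension reasons. Hence $W^{B_0}$ is fixed by $\bigcup_mt^mU_0t^{-m}$, which is
the whole upper unipotent subgroup. Every vector of $W$ lies in some $W^{B_0}$.
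So this subgroup acts trivially on $W$. Its conjugates generate $\SL_2(\field)$.
\end{proof}

\begin{prop}\label{prop:rankone}
Every nilpotent representation $W$ of $M$ has finite length.
\end{prop}
\begin{proof}
Descending chains of subrepresentations stabilize, because $W^\vee$ is a
noetherian module. Let $W_1\subseteq W_2\subseteq\cdots$ be an ascending chain.
All subquotients of $W$ are nilpotent. By Lemma~\ref{lem:torus}\ref{torus-a}, the
ranks of the $W_i^\vee$ over $\F_p[[T_0]]$ are bounded. So they are constant from
some index $j$ on.

By Lemma~\ref{lem:torus}\ref{torus-b}, $\SL_2(\field)$ acts trivially on
$W'=\bigcup_iW_i/W_j$. Then $W'=(W')^{T_0}$ is finite-dimensional by
Lemma~\ref{lem:torus}\ref{torus-a}, so the chain stabilizes.
\end{proof}

\subsection{Finite length of derived Jacquet modules}
\begin{thm}\label{thm:ranktwo}
Let $V$ be a subquotient of a nilpotent representation of $G$. Let $P=UM$ be a
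parabolic subgroup such that $M$ is split of semisimple rank at most one. Then
$\LL^i(U,V)$ has finite length for every $i$. In particular, this holds for all
proper parabolic subgroups if $G$ is split of semisimple rank at most two.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:nilpotent}, $\LL^i(U,V)$ is nilpotent, and it is
finite-dimensional if $M$ is a torus. Otherwise apply
Proposition~\ref{prop:rankone}.
\end{proof}

\end{document}
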